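\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\BC{\mathbb C}
\def\Qbar{\overline{\mathbb Q}}
\def\Gm{\mathbb G_{\mathrm m}}
\def\cO{\mathcal O}
\def\cM{\mathcal M}
\def\Gal{\mathrm{Gal}}
\def\tr{\mathrm{tr}}

\begin{document}
\title[Trace fields of Dehn fillings of arbitrary cone order]{On the trace fields of hyperbolic Dehn fillings of arbitrary cone order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Key words and phrases}: hyperbolic 3-orbifolds, Dehn filling, trace field, A-polynomial, cyclotomic fields, Hilbert irreducibility, Witt vectors.}
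\thanks{{\em 2020 Mathematics Subject Classification}: 57K32, 57K31, 11R18, 12E25.}

\begin{abstract}
Let $M_{p,q}$ be the orbifold Dehn filling of a 1-cusped hyperbolic 3-manifold $M$, with $g=\gcd(p,q)$ arbitrary. For all but finitely many $(p,q)\in\BZ^2$ we compute exactly the degree of its invariant trace field over a number field $F$ attached to $M$, and over the cyclotomic closure of any given finite extension of $F$. In particular, the trace field satisfies
\begin{equation*}
\deg K(M_{p,q})\asymp_M \frac{\varphi(g)}{g}\max\{|p|,|q|\}.
\end{equation*}
The results are unconditional.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{Main result}
Let $M$ be an orientable 1-cusped hyperbolic 3-manifold with meridian $\mu$ and longitude $\lambda$. Imposing the relation $\mu^p\lambda^q=1$ produces an orbifold $M_{p,q}$ with cone angle $2\pi/g$ along the core of the filling, where $g=\gcd(p,q)$. It is hyperbolic for all but finitely many $(p,q)\in\BZ^2$ \cite{Th}. The traces of its holonomy generate the trace field $K(M_{p,q})$, and their squares generate the invariant trace field $K_{p,q}$.

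For manifold fillings, Hodgson showed that the degrees of these fields tend to infinity (see \cite{LR}). Garoufalidis and Jeon found the rate of growth, conditionally.

\begin{theorem}[Garoufalidis--Jeon \cite{GJ}]\label{thm.GJ}
If Lehmer's conjecture holds, then the ratio of $\deg K(M_{p,q})$ to $\max\{|p|,|q|\}$, for coprime $p$ and $q$, lies between two positive constants depending on $M$.
\end{theorem}

Using Dimitrov's theorem \cite{Dim}, they removed the hypothesis when $p/q$ stays in certain compact intervals. Exact degrees in some one-parameter families of fillings of the Whitehead link were found by Hoste--Shanahan \cite{HS} and Filaseta--Garoufalidis \cite{FG}.

The purpose of this paper is to let the cone order $g$ vary freely together with the slope, and to let the ground field be enlarged. The order of magnitude is as follows.

\begin{theorem}\label{thm.order}
There is $C=C_M$ such that, for all but finitely many $(p,q)\in\BZ^2$,
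\begin{equation*}
\frac1C\,\frac{\varphi(g)}{g}\max\{|p|,|q|\}\le \deg K(M_{p,q})\le C\,\frac{\varphi(g)}{g}\max\{|p|,|q|\}.
\end{equation*}
\end{theorem}

This follows from an exact formula. Let $\widehat Y$ be the smooth projective model of the geometric component of the $A$-polynomial curve. Let $m,\ell$ be the holonomies of $\mu,\lambda$, regarded as functions on $\widehat Y$, and let $o\in\widehat Y$ be the complete structure. Write
\begin{equation*}
m^p\ell^q=w^n,\qquad w\in\Qbar(\widehat Y),\quad w(o)=1,
\end{equation*}
with $n$ maximal. Then $n/g$ is a bounded integer. The degree $\|(p,q)\|_M$ of $m^p\ell^q$ is the Culler--Shalen norm. Let $\tau(p,q)$ be the number of solutions of $w=e^{2\pi i/n}$, counted with multiplicity, at which $m$ and $\ell$ are roots of unity. It is bounded, and it vanishes when $n$ is large. Finally, $F$ is a number field depending only on $M$, specified in Section \ref{sub.A}, and $L^c$ denotes the field obtained from $L$ by adjoining all roots of unity.

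\begin{theorem}\label{thm.main}
Let $L\supset F$ be a number field. For all but finitely many $(p,q)\in\BZ^2$, the field $FK_{p,q}$ contains $\cos(2\pi/n)$, and for every field $E$ with $F(\cos(2\pi/n))\subset E\subset L^c$,
\begin{equation*}
[EK_{p,q}:E]=e_n\Big(\frac{\|(p,q)\|_M}{n}-\tau(p,q)\Big),
\end{equation*}
where $e_1=e_2=\frac12$ and $e_n=1$ for $n\ge3$.
\end{theorem}

For instance, when $F=\BQ$, the maximal abelian subfield of $K_{p,q}$ is $\BQ(\cos(2\pi/n))$ and
\begin{equation}\label{eq.Q}
\deg K_{p,q}=\frac{\varphi(n)}{2}\Big(\frac{\|(p,q)\|_M}{n}-\tau(p,q)\Big).
\end{equation}
In this case a number field that is not abelian lies in only finitely many of the $K_{p,q}$.

Theorem \ref{thm.main} rests on an irreducibility theorem for the intersection of a curve with a torsion coset, Theorem \ref{thm.curve}. For cosets of a fixed direction, that is, for a fixed slope, this is due to Dvornicich and Zannier \cite{DZ}. When the direction varies, one meets Schinzel's problem of factoring lacunary polynomials. His method \cite{Sch} controls only non-reciprocal factors; see \cite{FG} for this obstruction in the setting of Dehn filling.

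We do not make the finite exceptional set explicit, determine the Galois group of $K_{p,q}$, or treat fillings of several cusps.

\subsection{Key observation}
The filling equation is a polynomial $f(t)$ of degree about $N$, with boundedly many terms and with cyclotomic integer coefficients. As a model, suppose that its non-torsion roots fall into two Galois-stable sets $Z,Z'$ of equal size, and put
\begin{equation*}
S(k)=\sum_{t\in Z}t^k-\sum_{t\in Z'}t^k .
\end{equation*}
Although $t^k$ has degree $k$ as a function of $t$, it agrees at the roots with a function of degree only about $\sqrt N$ on a cyclic cover of $\widehat Y$. The arithmetic Hodge index theorem on this cover shows that $S(k)$ has size at most $N^{3/4+O(\epsilon)}$ for $k\le\epsilon N\log N$. For $k\ge N$ this is much smaller than $k$.

On the other hand, the class of $S(k)$ modulo $k$ is determined by the earlier terms. Over $\BQ$, for example, $S(k)\equiv S(1) \pmod k$ for prime $k$, and smallness turns this into an equality. This use of power sums goes back to Dobrowolski \cite{Dob}, and related congruences underlie \cite{Dim}. It forces $S(k)$ to grow no faster than a sum of powers of roots of unity. But many roots of $f$ have modulus at least $1+c/N$, and by the time $k=\epsilon N\log N$ they have made $S(k)$ grow by a power of $N$.

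There are three obstacles to this plan. First, the cone order may be divisible by every prime in the relevant range, and then there are no Frobenius automorphisms to solve the congruences. We replace them by an extension of Loxton's theorem \cite{Lox} to power series (Proposition \ref{prop.lox}). Second, over a non-abelian field the congruences need not have small solutions. We prove that they indeed have none but zero (Proposition \ref{prop.nonab}). Third, near a boundary slope some roots lie far from the unit circle. These are the roots that necessitate Lehmer's conjecture in \cite{GJ}, and we suppress them with a polynomial weight.

\section{Preliminaries}

\subsection{The $A$-polynomial}\label{sub.A}
A curve in $\Gm^2$ is assumed to be defined and irreducible over $\Qbar$. A polynomial in $\BZ[x^{\pm1},y^{\pm1}]$ is \emph{tempered} if its coefficients at the corners of its Newton polygon are $\pm1$ and the nonzero roots of its edge polynomials are roots of unity. Edge polynomials are multiplicative, so factors of tempered polynomials are tempered. A curve is \emph{tempered} if a tempered polynomial vanishes on it. By taking norms and pull-backs, one sees that this property passes to images and to components of preimages under isogenies.

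A curve $Y$ is \emph{saturated} if no monomial $x^iy^j$ with $\gcd(i,j)=1$ is a proper power in $\Qbar(Y)$. Such a curve is not a translate of a subtorus.

Let $X_0$ be the component of the $\mathrm{PSL}_2(\BC)$-character variety of $M$ containing the complete structure. Let $Y_0\subset\Gm^2$ be the corresponding component of the $A$-polynomial curve, in the coordinates $(m,\ell)$, and let $\iota$ be the inversion of $\Gm^2$. We use the following known facts.

\begin{theorem}\label{thm.geom}
\begin{enumerate}
\item \cite{Th,NZ} The function $u=\log m$ is a local coordinate at $o$, and $v=\log\ell$ is an odd function of $u$ with $v'(0)\notin\BR$. For all but finitely many $(p,q)$, the holonomy of $M_{p,q}$ corresponds to the solution $P_{p,q}$ near $o$ of $pu+qv=2\pi i$. These points are not torsion, and they tend to $o$.
\item \cite{CCGLS,CL} The curve $Y_0$ is tempered.
\item \cite[Theorem 3.1]{Dun} Restriction to the boundary maps $X_0$ birationally to $Y_0/\iota$.
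\end{enumerate}
\end{theorem}

Let $\Lambda$ be the group of $w\in\Qbar(\widehat Y)$ such that $w(o)=1$ and some positive power of $w$ is a monomial in $m,\ell$. It embeds in the group of divisors supported at the ideal points. By (1) it is therefore free of rank two, and it contains $\langle m,\ell\rangle$ with finite index. The integer $n/g$ divides this index. The degree is a norm on $\Lambda$, so $\|(p,q)\|_M\asymp\max\{|p|,|q|\}$.

A basis $(x,y)$ of $\Lambda$ maps $\widehat Y$ birationally onto a curve $Y\subset\Gm^2$. This curve is saturated, and it is tempered because an isogeny maps it onto $Y_0$. By (1), $\iota$ acts on $\widehat Y$ and fixes $o$. Hence it inverts every element of $\Lambda$, and $\iota Y=Y$. We let $F$ be any number field over which $X_0$ and $Y$ are defined.

\subsection{Torsion points and heights}
We write $h$ for the absolute logarithmic height. A \emph{torsion coset} is a translate of a one-dimensional subtorus of $\Gm^2$ by a torsion point.

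\begin{theorem}\label{thm.tools}
\begin{enumerate}
\item \cite{Zh} If a curve in $\Gm^2$ is not a torsion coset, then for some $c>0$ it has only finitely many points with $h(x)+h(y)<c$. In particular it has finitely many torsion points.
\item \cite{AZ} If $t\in\Qbar^{*}$ is not a root of unity, then $h(t)\gg_\epsilon[\BQ^c(t):\BQ^c]^{-1-\epsilon}$ for every $\epsilon>0$.
\item \cite[Corollary 1]{DZ} Let $L$ be a number field and let $H\in L^c[X,U]$ have positive degree in $U$. If $H(X^j,U)$ is irreducible over $L^c$ for all $j\ge1$, then $H(\zeta,U)$ is irreducible over $L^c$ for all but finitely many roots of unity $\zeta$.
\end{enumerate}
\end{theorem}

\subsection{Reduction to an irreducibility theorem}
The rest of the paper proves the following statement.

\begin{theorem}\label{thm.curve}
Let $Y\subset\Gm^2$ be a tempered saturated curve defined over a number field $L$. For all but finitely many torsion cosets $T$, the non-torsion points of $Y\cap T$ form a single orbit under $\Gal(\Qbar/L^c)$, and the intersection is transverse at these points.
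\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm.order} and \ref{thm.main}, assuming Theorem \ref{thm.curve}]
The function $w$ is a primitive monomial in $x,y$, and $P=P_{p,q}$ lies on the torsion coset $T=\{w=\zeta\}$, where $\zeta=e^{2\pi i/n}$. Each coset arises from finitely many pairs $(p,q)$.

At a given ideal point, at most one pair $w^{\pm1}$ of primitive monomials is finite and nonzero. So, with finitely many exceptions, the fibre $w^{-1}(\zeta)\subset\widehat Y$ contains no ideal point. By transversality, the set $W$ of non-torsion points of $Y\cap T$ then has
\begin{equation*}
|W|=\deg w-\tau(p,q)=\|(p,q)\|_M/n-\tau(p,q).
\end{equation*}
The curve has finitely many torsion points, and $dw/w$ has boundedly many zeros. Hence $\tau$ is bounded, and it vanishes for large $n$.

Since $P_{p,q}\to o$ and $P_{p,q}\ne o$, Theorem \ref{thm.geom}(3) shows that $FK_{p,q}$ is, with finitely many exceptions, the field of definition over $F$ of the unordered pair $\{P,P^{-1}\}$. It contains $w(P)+w(P)^{-1}=2\cos(2\pi/n)$. Every conjugate of this pair over $E$ has the form $\{P',P'^{-1}\}$ with $P'\in W$, and by Theorem \ref{thm.curve} all of these occur. There are $e_n|W|$ of them. This proves Theorem \ref{thm.main}.

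The trace field is generated by boundedly many traces, each at most quadratic over $K_{p,q}$. Hence
\begin{equation*}
\deg K(M_{p,q})\asymp[FK_{p,q}:F]\asymp\varphi(n)|W|.
\end{equation*}
Here $|W|\asymp\deg w$, since $|W|\ge1$ and $\tau$ is bounded. Also $\varphi(n)/n\asymp\varphi(g)/g$. This proves Theorem \ref{thm.order}.
\end{proof}

\begin{remark}
For the figure-eight knot we have $m=x$ and $\ell=y^2$ on the curve
\begin{equation*}
y+y^{-1}=2+x+x^{-1}-x^2-x^{-2}.
\end{equation*}
The orders of $(x,y)$ at the ideal points are $(\pm1,\pm2)$, and $y$ is not a square, so the curve is saturated and $F=\BQ$. Its torsion points are $(1,1)$, $(-1,-1)$ and $(e^{\pm2\pi i/3},1)$. Here $n=\gcd(p,2q)$, and for $n\ge4$ formula \eqref{eq.Q} reads
\begin{equation*}
\deg K_{p,q}=\frac{\varphi(n)}{n}\max\{|p|,4|q|\}.
\end{equation*}
\end{remark}

The manifold plays no further role, and from now on $p$ and $\ell$ denote primes.

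\section{The roots of the Dehn-filling polynomial}\label{sec.roots}

Fix a tempered saturated curve $Y$. Let $A\in\BZ[x,y]$ be the irreducible polynomial vanishing on it. Its zero set is the union of the conjugates of $Y$. Consider a sequence of torsion cosets $T$ with pairwise distinct directions. After passing to a subsequence and making one monomial change of coordinates, they are parametrized by
\begin{equation*}
x=\xi_1t^a,\qquad y=\xi_2t^N,\qquad 1\le a\le N,\quad \gcd(a,N)=1,
\end{equation*}
where $\xi_1,\xi_2$ are roots of unity, $N\to\infty$ and $a/N\to\alpha$. Moreover we may assume one of the following.
\begin{itemize}
\item[(I)] The linear form $\alpha i+j$ attains its maximum on the Newton polygon of $A$ at a single corner.
\item[(II)] We have $\alpha=0$, and the Newton polygon has a horizontal top edge.
\end{itemize}
Indeed, if the limit direction is the outer normal of an edge, we move it to $(0,1)$; otherwise we only permute and invert the coordinates.

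In case (II), let $c(x)$ be the leading coefficient of $A$ with respect to $y$. Let $d$ be the number of its nonzero roots, with multiplicity, and let $\delta(x)$ be the distance from $x$ to these roots. In case (I), put $d=1$. Set
\begin{equation*}
f(t)=A(\xi_1t^a,\xi_2t^N).
\end{equation*}
By a root we mean a nonzero root of $f$, and we identify it with the point $(x,y)$.

Throughout, $N$ is large. All estimates are uniform in $\xi_1,\xi_2$, so they apply to every Galois conjugate of $T$. For an algebraic number $\beta$, let $\|\beta\|$ be the root mean square of the absolute values of its conjugates. This is a Euclidean norm, and $\|\beta\|\ge1$ for a nonzero algebraic integer. We write $|\cdot|_\kappa$ for the $l^\kappa$-norm of a vector, or of the coefficients of a polynomial.

\begin{lemma}\label{lem.roots}
The roots are algebraic integers, and the following hold.
\begin{itemize}
\item[(a)] In case \textup{(I)}, every root has $|y|\ll1$. In case \textup{(II)}, every root has $|x|\le2$ and $|y|\ll(\delta(x)+a/N)^{-d}$. In both cases $|y|\le N^{O(1)}$.
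\item[(b)] A sector of angle $\theta$ at the origin contains $O(N\theta+1)$ roots.
\item[(c)] A non-torsion root has degree at least $N^{1-o(1)}$ over $\BQ^c$. At such a root, $A_y\ne0$ and $axA_x+NyA_y\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
The monomials of $A$ give distinct powers of $t$, so the leading coefficient of $f$ is a root of unity. In case (I), the top exponent exceeds the others by $\gg N$, which gives (a).

In case (II), suppose $|y|>1$. Then $|x|=|y|^{a/N}$ and $|y\,c(x)|\ll|x|^{O(1)}$. If $|x|>2$, then $|c(x)|\gg1$. This gives $|y|\ll1$ and hence $|x|=1+o(1)$, a contradiction. Thus $|x|\le2$ and $|y|\delta(x)^d\ll1$. If $|y|\ge e$, then $\delta(x)\ge|x|-1\ge a/N$, and (a) follows. For $|y|<e$ the bound on $|y|$ is trivial.

Part (b) is a standard property of polynomials with boundedly many terms. By Descartes' rule, the real part of $f$ has $O(1)$ sign changes along a ray. So the argument of $f$ changes by $O(1)$ along a ray free of roots, and the argument principle applies.

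By (a), $h(t)\ll(\log N)/N$, so Theorem \ref{thm.tools}(2) gives the degree bound in (c). Neither polynomial in (c) vanishes identically on a conjugate of $Y$, since $Y$ is not a translate of a subtorus. By B\'ezout's theorem, their zeros on $\{A=0\}$ have bounded degree over $\BQ$.
\end{proof}

The next lemma is a form of the large sieve.

\begin{lemma}\label{lem.sieve}
Let $U$ be a set of roots with $|y|\le e^b$, where $b\ge0$. Every complex polynomial $V$ of degree at most $D$ satisfies
\begin{equation*}
\sum_{t\in U}|V(t)|^2\ll N(\log N)\,e^{2(b+1)D/N}|V|_2^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Bound $|V(t)|^2$ by its Poisson integral over the circle of radius $e^{(b+1)/N}$. At angular distance $\theta$ from $t$, the Poisson kernel is $\ll\min(N,1/\theta)$. By Lemma \ref{lem.roots}(b), the sum of the kernels is $\ll N\log N$.
\end{proof}

For a set $Z$ of roots, put $S_Z(k)=\sum_{t\in Z}t^k$. Let $K_0=\lfloor N/(4d)\rfloor$.

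\begin{lemma}\label{lem.energy}
Every set $Z$ of roots satisfies $\sum_{k\le K_0}\|S_Z(k)\|^2/k\ll N\log^2N$.
\end{lemma}

\begin{proof}
Choose $\varrho=N^{-C/N}$ so that $\varrho|t|\le e^{-1/N}$ for all conjugates of all roots. Since $|1-z\bar z'|\ge|z-z'|$ in the unit disc,
\begin{equation*}
\sum_{k\ge1}\frac{\varrho^{2k}|S_Z(k)|^2}{k}=-\sum_{t,t'\in Z}\log|1-\varrho^2t\bar t'|\le-\sum_{t\ne t'}\log|t-t'|+O(N\log N).
\end{equation*}
The product of the $t-t'$ is a nonzero algebraic integer. Averaging over all embeddings, we see that the terms with $k\le N/\log N$ contribute $O(N\log N)$.

For the other terms, it suffices to prove $\sum_{k\le K_0}|S_Z(k)|^2\ll N^2\log N$ in each embedding. In case (I), this is the dual form of Lemma \ref{lem.sieve}.

In case (II), divide $Z$ into $Z_0=\{|y|\le e\}$ and $Z_b=\{e^b<|y|\le e^{b+1}\}$ for $b\ge1$. On $Z_b$ we have $\delta(x)+a/N\ll e^{-b/d}$. Thus $Z_b$ lies in $O(a)$ sectors of angle $O(e^{-b/d}/a)$, and $a\ll Ne^{-b/d}$ if $Z_b$ is nonempty. Hence $|Z_b|\ll Ne^{-b/d}$. The dual form of Lemma \ref{lem.sieve} gives
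\begin{equation*}
\sum_{k\le K_0}|S_{Z_b}(k)|^2\ll N^2(\log N)\,e^{-b/(2d)} .
\end{equation*}
Now sum the square roots over $b$.
\end{proof}

We also need many roots outside the unit circle.

\begin{lemma}\label{lem.good}
There are a conjugate $Y^*$ of $Y$ and a point $P_*=(x_*,y_*)\in Y^*(\BC)$, with $|y_*|>1$, that have the following property. Every sufficiently small fixed neighborhood of $P_*$ contains $\gg N$ non-torsion points of $Y^*\cap T$, and $|f'(t)|\gg N$ at these points. In case \textup{(II)} we may assume that $x_*^s=-1$, where $s$ is a common multiple of the orders of the nonzero roots of $c$.
\end{lemma}

In case (I) we put $s=1$.

\begin{proof}
The form $dx/x-\alpha\,dy/y$ is nonzero on each conjugate of $Y$. Otherwise its residues would show that $\alpha$ is rational and that $Y$ is a translate of a subtorus. Hence $\alpha xA_x+yA_y$ has finitely many zeros on $\{A=0\}$. We look for $P_*$ outside these zeros, with $|y_*|>1$ and $|x_*|=|y_*|^\alpha$.

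In case (I), note that $f$ has $\gg N$ roots, each of bounded multiplicity, so it has non-torsion roots. They have large degree, and $h(x)\le h(y)$. By Theorem \ref{thm.tools}(1) and Lemma \ref{lem.roots}(a), some conjugate of such a root satisfies $1+C^{-1}\le|y|\le C$ and $|x|=|y|^{a/N}$. Take a limit point. The zero set of the harmonic function $\log|x|-\alpha\log|y|$ has no isolated points, so we can move the limit point slightly to obtain $P_*$.

In case (II), the conjugates of $Y$ have the same Newton polygon. So $Y$ has a branch on which $y\to\infty$ and $x$ tends to a root of unity. Since $x$ is an open map, this branch contains an arc with $|x|=1$ and $|y|>2$. For large $s$ the arc contains a suitable point with $x^s=-1$.

Near $P_*$, the functions $\psi_N=\log x-(a/N)\log y$ converge to a local coordinate whose value at $P_*$ is purely imaginary. The coset $T$ is cut out by a condition $N\psi_N\in i\theta+2\pi i\BZ$ with $\theta$ real. This gives $\gg N$ points, of which $O(1)$ are torsion. Finally, $tf'(t)=axA_x+NyA_y$.
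\end{proof}

\section{Cancellation in power sums}

\subsection{An inequality on curves}
The first lemma applies the regularized energy method of Favre and Rivera-Letelier \cite{FRL} to a divisor of degree zero on a curve of any genus. For a place $v$ of a number field $E$, let $|\cdot|_v$ extend the usual absolute value on $\BQ_v$, and put $n_v=[E_v:\BQ_v]/[E:\BQ]$.

\begin{lemma}\label{lem.hodge}
Let $X$ be a smooth projective geometrically irreducible curve over $E$. Let $P_i\in X(E)$ be finitely many distinct points, with local parameters $u_i\in E(X)$. Suppose that at every place $v$ they have pairwise disjoint neighborhoods $B_{i,v}\subset X(\BC_v)$, which $u_i$ identifies analytically with the discs $|u_i|_v<\rho_{i,v}$. Assume $\rho_{i,v}=1$ for almost all $v$. Let $\nu_i\in\BQ$ have sum zero, and let $G\in E(X)$ satisfy $|G|_v\le R$ on all archimedean discs. Then
\begin{equation*}
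\Big\|\sum_i\nu_iG(P_i)\Big\|^2\le2R^2(\deg G)\sum_i\nu_i^2\sum_vn_v\log\frac1{\rho_{i,v}} .
\end{equation*}
\end{lemma}

\begin{proof}
We may assume $\nu_i\in\BZ$. Let $g_v$ be a N\'eron function of the divisor $\nu=\sum\nu_iP_i$, and write $g_v=-\nu_i\log|u_i|_v+\gamma_{i,v}+o(1)$ near $P_i$. The sum $\sum_vn_v\sum_i\nu_i\gamma_{i,v}$ is the global N\'eron pairing of $\nu$ with itself \cite{Gr}. It is a negative multiple of the N\'eron--Tate height of $\nu$ \cite{Hr}, so it is at most zero. Put
\begin{equation*}
\mathcal E_v=\sum_i\nu_i\big(\gamma_{i,v}-\nu_i\log\rho_{i,v}\big).
\end{equation*}
It now suffices to prove that $\mathcal E_v\ge0$ at finite places, and that $|\sum\nu_iG(P_i)|_v^2\le2R^2(\deg G)\,\mathcal E_v$ at infinite places. By continuity, we may first shrink the discs slightly at the place in question.

Define $\tilde g$ to be $g_v+\nu_i\log(|u_i|_v/\rho_{i,v})$ on $B_{i,v}$ and $g_v$ elsewhere. Then $\mathcal E_v=\sum\nu_i\tilde g(P_i)$.

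Let $v$ be finite. After a finite extension, there is a regular semistable model in which each $B_{i,v}$ is the residue disc of a smooth point of the special fibre \cite{BL}. Let $\bar\nu$ be the closure of $\nu$. Let $\Phi$ be a vertical $\BQ$-divisor such that $\bar\nu+\Phi$ is orthogonal to all vertical divisors. Up to an additive constant, $g_v$ is the normalized intersection number with $\bar\nu+\Phi$. So $\tilde g$ takes the constant value $\Phi\cdot\bar P_i$ on $B_{i,v}$. Therefore $\mathcal E_v=\Phi\cdot\bar\nu=-\Phi^2\ge0$.

Let $v$ be infinite. Then $\Delta\tilde g=-2\pi\sum\nu_i\sigma_i$, where $\sigma_i$ is the uniform probability measure on $\partial B_{i,v}$. By the mean value property, $\mathcal E_v=\frac1{2\pi}\int|\nabla\tilde g|^2$. Let $\tilde G$ equal $G$ where $|G|\le R$ and $R^2/\bar G$ elsewhere. Then $\int|\nabla\tilde G|^2=4\pi R^2\deg G$, and
\begin{equation*}
\sum\nu_iG(P_i)=\sum\nu_i\int\tilde G\,d\sigma_i=\frac1{2\pi}\int\nabla\tilde G\cdot\nabla\tilde g .
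\end{equation*}
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Weighted power sums}
Let $W$ be the set of non-torsion points of $Y\cap T$. For $k\ge1$ and $r\ge0$, put
\begin{equation}\label{eq.G}
G_{k,r}=\sum_{i=0}^r\binom ri\frac{(-x^s)^i\,t^k}{k+isa}
=\frac{t^k}{k}\int_0^\infty e^{-\theta}\big(1-x^se^{-\theta sa/k}\big)^r\,d\theta .
\end{equation}
This is the primitive of $t^{k-1}(1-x^s)^r$ with respect to $t$ that vanishes at zero. Differentiation shows that
\begin{equation}\label{eq.parts}
t^k(1-x^s)^r=(k+rsa)G_{k,r}-rsa\,G_{k,r-1},
\end{equation}
where the last term is absent if $r=0$. For a function $\nu$ on a set of roots, write $\nu(G)=\sum\nu(t)G(t)$.

\begin{proposition}\label{prop.small}
Let $\nu:W\to\BZ$ satisfy $|\nu|\le Q$, and let $k\le N\log N$. Then
\begin{equation*}
k\,\|\nu(G_{k,r})\|\ll R\,\big(QN^{3/4}\log N+|\nu(1)|\big)
\end{equation*}
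in each of the following situations, for a suitable constant $C$:
\begin{itemize}
\item[(a)] $r=0$ and $R=N^{Ck/N}$;
\item[(b)] case \textup{(I)} holds, $r=0$ and $R=C^{k/N}$;
\item[(c)] case \textup{(II)} holds, $dk/N\le r\le\Theta k/N$ with $\Theta$ fixed, and $R=C^r$, where $C$ depends on $\Theta$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The cover.} By the pigeonhole principle there is a nontrivial integer relation
\begin{equation*}
j_0k=j_1a+j_2N,\qquad 0\le j_0\le\sqrt N,\quad|j_1|\le\sqrt N.
\end{equation*}
Here $j_0\ne0$ because $\gcd(a,N)=1$, and $|j_2|\ll\sqrt N\log N$. We may assume $\gcd(j_0,j_1,j_2)=1$. Since $Y$ is saturated, the equation
\begin{equation*}
z^{j_0}=(x/\xi_1)^{j_1}(y/\xi_2)^{j_2}
\end{equation*}
defines an irreducible cover of $Y$. Let $X$ be its smooth projective model, and lift $W$ to $X$ by setting $z=t^k$. Replacing $t^k$ by $z$ in \eqref{eq.G} turns $kG_{k,r}$ into a rational function $G$ on $X$ of degree $\ll\sqrt N\log N$. Let $E$ be a number field over which all these data are defined.

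\emph{The discs.} Let $P=(x_0,y_0)\in W$. Put $x=x_0(1+u)$ and $y=y_0(1+\eta)$, and expand $A=\sum c_{ij}u^i\eta^j$. By Lemma \ref{lem.roots}(c), both $c_{01}$ and $J=N+ac_{10}/c_{01}$ are nonzero. Set
\begin{equation*}
H_v=\max_{i,j}\big\{|c_{ij}/c_{01}|_v,\ |1/J|_v\big\},\qquad
\lambda=\lambda_v(P)=\begin{cases}|j_0|_v/H_v,&v\nmid\infty,\\ 1/(C_1NH_v),&v\mid\infty,\end{cases}
\end{equation*}
where $C_1$ is a large constant. The numbers $x_0,y_0,J,j_0$ have height $\ll\log N$. Hence
\begin{equation}\label{eq.radii}
\sum_vn_v\log(1/\lambda_v(P))\ll\log N .
\end{equation}

By the implicit function theorem, the part of $\{A=0\}$ in the region $|u|_v<\lambda^2$, $|\eta|_v<\lambda$ is the graph of an analytic function $\eta(u)$ with $|\eta(u)|_v\le|u|_v/\lambda$. On the disc $|u|_v<\lambda^2$, the function
\begin{equation*}
(1+u)^N(1+\eta(u))^{-a}-1=Ju+\cdots
\end{equation*}
is bounded by $1$. By Cauchy's estimates, it has no zero with $0<|u|_v<\lambda^5$. So $P$ is the only point of $W$ with $|u|_v,|\eta|_v<\lambda^5$.

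Take as the disc around $P$ the part of the graph with $|u|_v<\lambda^7$. On it, $|u|_v,|\eta|_v<\lambda^6$. If two such discs met, the center with the smaller $\lambda$ would lie within $\lambda^5$ of the other center. So the discs are disjoint. The binomial series for $(1+u)^{j_1/j_0}(1+\eta)^{j_2/j_0}$ converges on them; at finite places this is because $\lambda^6\le|j_0|_v^2$. Thus they lift to disjoint discs in $X$.

\emph{The size of $G$.} On an archimedean disc, each of $x,y,z$ varies by a factor $1+O(1/N)$. In situations (a) and (b), Lemma \ref{lem.roots}(a) gives $|G|\ll R$ there. In situation (c), we use
\begin{equation*}
|1-x^se^{-\theta sa/k}|\le|1-x^s|+O(\theta a/k),\qquad\int_0^\infty e^{-\theta}\theta^r\,d\theta\le r^r .
\end{equation*}
Since $|1-x^s|\ll\delta(x)$ and $r/k\le\Theta/N$, Minkowski's inequality in \eqref{eq.G} gives
\begin{equation*}
|G|\ll\max(1,|y_0|)^{k/N}\big(C_2(\delta(x_0)+a/N)\big)^r .
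\end{equation*}
As $k/N\le r/d$, this is $\ll C^r$ by Lemma \ref{lem.roots}(a).

Finally, subtract from $\nu$ its mean on $W$. The mean contributes $O(R|\nu(1)|)$. By Lemma \ref{lem.hodge} and \eqref{eq.radii}, the square of the norm of the remaining contribution is $\ll R^2\cdot\sqrt N\log N\cdot Q^2N\log N$.
\end{proof}

\section{Congruences for power sums}

Let $\cO$ be the ring of integers of $\BQ^c$, and let $\mu_n$ be the group of $n$-th roots of unity. A \emph{ghost sequence} over a ring $\mathcal R$ is a sequence $S$ given by
\begin{equation*}
-zg'(z)/g(z)=\sum_{k\ge1}S(k)z^k,\qquad g\in1+z\mathcal R[[z]].
\end{equation*}
These are the ghost components of Witt vectors, and they form a group under addition. The polynomial $\prod_{t\in Z}(1-tz)$ gives $S_Z$. The polynomial $1-\xi z^j$ gives the sequence $e_{j,\xi}$, where $e_{j,\xi}(k)=j\xi^{k/j}$ if $j\mid k$, and $e_{j,\xi}(k)=0$ otherwise.

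We recall the Euclidean structure of cyclotomic fields. The norm on $\BQ(\mu_n)$ is the tensor product of the norms on the prime power factors. Let $\mu$ be a nontrivial finite group of roots of unity of $p$-power order, and let $H$ be a Euclidean space. Consider an element $\beta=\sum_{\xi\in\mu}\xi\,T(\xi)$ of $\BQ(\mu)\otimes H$. Let $u$ be obtained from $T$ by subtracting its mean on each coset of $\mu_p$. Then $u$ depends only on $\beta$, and
\begin{equation}\label{eq.centered}
\|\beta\|^2=\frac p{p-1}\,|u|_2^2 .
\end{equation}
Indeed, distinct roots of unity have inner product $-1/(p-1)$ if they are in the same coset, and $0$ otherwise. We call $u$ the \emph{centered coefficients} of $\beta$.

For $k\ge1$, let $\gamma_k$ be the automorphism of $\BQ^c$ that, for every $p$, raises the roots of unity of $p$-power order to the power $k/p^{v_p(k)}$. Note that $\gamma_{jk}=\gamma_j\gamma_k$.

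\subsection{Cyclotomic coefficients}
Roots of unity span $\cO$. Removing one coefficient at a time, we can therefore write any $g\in1+z\cO[[z]]$ as a product of factors $(1-\xi z^j)^{\pm1}$, with $\xi$ a root of unity. The product is far from unique, and we show that it can be chosen short. For $K=1$ this is a form of Loxton's theorem \cite{Lox}, whose induction on primes we adapt.

\begin{proposition}\label{prop.lox}
Let $0<\epsilon<\frac12$. Let $S$ be a ghost sequence over $\cO$, and put $\mathcal E=\sum_{k\le K}\|S(k)\|^2/k$. There are integers $b_{j,\xi}$, with $j\le K$ and $\xi$ a root of unity, such that
\begin{equation*}
S(k)=\sum_{j,\xi}b_{j,\xi}\,e_{j,\xi}(k)\quad(k\le K),\qquad\sum_{j,\xi}j\,b_{j,\xi}^2\ll_\epsilon K^{2\epsilon}\mathcal E^{1+\epsilon}.
\end{equation*}
\end{proposition}

\begin{proof}
\emph{Step 1: separating the primes.} Write $\xi=\prod\xi_p$, with $\xi_p$ of $p$-power order. Put
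\begin{equation*}
e^*_{j,\xi}(k)=j\prod_p\xi_p^{\,p^{v_p(k/j)}}\quad\text{if }j\mid k,\qquad e^*_{j,\xi}(k)=0\quad\text{otherwise}.
\end{equation*}
Then $\gamma_k^{-1}e_{j,\xi}(k)=e^*_{j,\gamma_j^{-1}\xi}(k)$. So we may replace $S(k)$ by $\gamma_k^{-1}S(k)$ and $e$ by $e^*$.

For $n\ge1$ and real $K>0$, let $\Gamma(n,K)$ be the group generated by the $e^*_{j,\xi}$ with $\xi\in\mu_n$. Here both $j$ and the argument $k$ range over the integers up to $K$ whose prime factors divide $n$. Give this group the norm $|S|^2=\sum\|S(k)\|^2/k$. Our sequence lies in $\Gamma(n,K)$ for some $n$ divisible by all primes up to $K$.

Put $\kappa=2+2\epsilon$. We claim that every $S\in\Gamma(n,K)$ has a representation with
\begin{equation}\label{eq.claim}
\sum_{j,\xi}\big(j^{1/2-\epsilon}|b_{j,\xi}|\big)^\kappa\le|S|^\kappa\prod_{p\mid n}C_p,\qquad C_p=1+O_\epsilon(p^{-1-\epsilon}).
\end{equation}
The nonzero numbers $j^{1/2-\epsilon}|b_{j,\xi}|$ are at least $1$, so the same bound holds for the sum of their squares. Thus \eqref{eq.claim} implies the proposition. We prove it by induction on the number of prime factors of $n$. The case $n=1$ is trivial.

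\emph{Step 2: choosing the representation at one prime.} Write $\mu_n=\mu\times\mu_{n'}$, where $\mu$ is the $p$-primary part. Group the terms of a representation of $S$ according to $h=v_p(j)$ and to $\xi_p$. This gives elements $B_h(\xi)\in\Gamma(n',K/p^h)$, for $h\ge0$ and $\xi\in\mu$. Let $S_h(k)=S(p^hk)$ for $p\nmid k$. Then $|S|^2=\sum p^{-h}|S_h|^2$, and
\begin{equation*}
S_h=\sum_{\xi\in\mu}\xi\,T_h(\xi),\qquad T_h=p^hB_h+U_h,\qquad U_0=0,\quad U_{h+1}(\xi)=\sum_{\eta^p=\xi}T_h(\eta).
\end{equation*}
In passing from $h$ to $h+1$, sequences are restricted to a shorter range. This does not increase norms.

The following move leaves $S$ unchanged. Choose a coset $I=\eta\mu_p$ and an element $B\in\Gamma(n',K/p^h)$. Subtract $B$ from $B_h(\xi)$ for every $\xi\in I$, and add it to $B_{h+1}(\eta^p)$.

We treat $h=0,1,\dots$ in turn. Let $u_h$ be the centered coefficients of $S_h$, and put $r_h=u_h-U_h$. Then $p^hB_h-r_h$ is constant on each coset $I$. Choose $\xi_I\in I$ minimizing $|r_h|$, and use the move to arrange $B_h(\xi_I)=0$. On $I$ we then have
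\begin{equation*}
p^hB_h=r_h-r_h(\xi_I),\qquad T_h=u_h-r_h(\xi_I),\qquad\text{so that}\quad U_{h+1}(\xi_I^p)=-p\,r_h(\xi_I).
\end{equation*}
Therefore $p^h|B_h(\xi)|\le2|r_h(\xi)|$ and $|U_{h+1}|_2\le\sqrt p\,|r_h|_2$.

\emph{Step 3: the estimate.} By the induction hypothesis, applied to each $B_h(\xi)$, it remains to prove
\begin{equation}\label{eq.local}
\sum_{h\ge0}\big(p^{h(1/2-\epsilon)}|B_h|_\kappa\big)^\kappa\le C_p|S|^\kappa .
\end{equation}
Let $\xi_0$ maximize $|u_0|$, and put
\begin{equation*}
\delta^2=\sum_{\xi\ne\xi_0}|u_0(\xi)|^2,\qquad X^2=\sum_{h\ge1}p^{-h}|S_h|^2 .
\end{equation*}
Since $r_0=u_0$, we have $\sum_I|u_0(\xi_I)|^2\le\delta^2/(p-1)$. Hence $|U_1|_2\le\sqrt{2p}\,\delta$, and by iteration $p^{-h/2}|r_h|_2\le\sqrt h\,X+\sqrt2\,\delta$ for $h\ge1$. So the terms $h\ge1$ of \eqref{eq.local} contribute at most $\theta_p(X^\kappa+\delta^\kappa)$, where $\theta_p$ is finite and tends to zero as $p\to\infty$. The term $h=0$ is at most $(2|S_0|)^\kappa$. This proves \eqref{eq.local} with some finite $C_p$ for every $p$.

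Now let $p$ be large, so that $\theta_p\le1$. As $|S_0|^\kappa+X^\kappa\le|S|^\kappa$, it suffices to show
\begin{equation}\label{eq.level0}
|B_0|_\kappa^\kappa+\theta_p\delta^\kappa\le\big(1+O(p^{-1-\epsilon})\big)|S_0|^\kappa .
\end{equation}
Normalize $|u_0|_2=1$, so that $|S_0|^2=p/(p-1)$. Then
\begin{equation*}
|B_0(\xi_0)|\le\sqrt{1-\delta^2}+\frac{\delta}{\sqrt{p-1}}\le|S_0|,\qquad\sum_{\xi\ne\xi_0}|B_0(\xi)|^\kappa\le(2\delta)^\kappa .
\end{equation*}
Fix a small $\delta_0=\delta_0(\epsilon)>0$. There are three cases.
\begin{itemize}
\item If $\delta\le4/\sqrt p$, these bounds give \eqref{eq.level0} directly.
\item If $4/\sqrt p<\delta\le\delta_0$, then $|B_0(\xi_0)|\le1-\delta^2/8$. The left side of \eqref{eq.level0} is at most $1-\delta^2/8+(2^\kappa+1)\delta^\kappa\le1$.
\item If $\delta>\delta_0$, then $|u_0|_\kappa^\kappa\le(1-\delta_0^2)^\epsilon$. Moreover $|B_0-u_0|_\kappa^\kappa\le p(p-1)^{-1-\epsilon}$, which tends to zero, as does $\theta_p$. So the left side is again at most $1$ for large $p$.\qedhere
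\end{itemize}
\end{proof}

\begin{corollary}\label{cor.model}
Let $K\le K'\le K^{1+o(1)}$ with $K\to\infty$, and let $\Delta$ be the least common multiple of the integers up to $K'/K$. Let $S$ be a ghost sequence over $\cO$ with $\sum_{k\le K}\|S(k)\|^2/k\le K^{1+o(1)}$. Then there is a sequence $\tilde S$ in $\cO$ such that
\begin{equation*}
\sum_{k\le K'}\|\tilde S(k)\|^2\le K^{2+o(1)},\qquad\frac{S(k)-\tilde S(k)}{k}\in\frac1\Delta\cO\quad(k\le K').
\end{equation*}
\end{corollary}

\begin{proof}
Proposition \ref{prop.lox} provides $b_{j,\xi}$ with $\sum jb_{j,\xi}^2\le K^{1+o(1)}$. Put $\tilde S=\sum b_{j,\xi}e_{j,\xi}$ for all $k$. The sequence $S-\tilde S$ comes from a series congruent to $1$ modulo $z^{K+1}$. It is therefore an integer combination of the $e_{j,\xi}$ with $j>K$, which proves the second assertion.

For the first, let $\tr$ denote the mean of the conjugates. We claim that every root of unity $\omega\ne1$ satisfies
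\begin{equation*}
\Big|\sum_{i\le I}\tr(\omega^i)\Big|\ll\log^2K\qquad(I\le K').
\end{equation*}
Let $n$ be the order of $\omega$. If $n\le K'^3$, summing the geometric series for each conjugate gives $O(n\log n/\varphi(n))$. If $n>K'^3$, each $\omega^i$ has order greater than $K'^2$, and so $|\tr(\omega^i)|\ll1/K'$. This proves the claim.

Write $b_j=(b_{j,\xi})_\xi$. By the divisor bound and the claim,
\begin{equation*}
\sum_{k\le K'}\|\tilde S(k)\|^2\le K^{o(1)}\sum_jj^2\sum_{i\le K'/j}\Big\|\sum_\xi b_{j,\xi}\xi^i\Big\|^2\le K^{o(1)}\sum_j\big(K'j|b_j|_2^2+j^2|b_j|_1^2\big).
\end{equation*}
Since $|b_j|_1\le|b_j|_2^2$, this is at most $K^{2+o(1)}$.
\end{proof}

\subsection{Non-abelian coefficients}
Fix a finite Galois extension $L/\BQ$. We call an element of $L^c$ \emph{traceless} if its trace to $\BQ^c$ is zero.

\begin{lemma}\label{lem.frob}
Let $X$ be large in terms of $L$, and let $b\ne0$ be a traceless integer of $L^c$ with $\|b\|\le X^{9/10}$. For at most a third of the primes $\ell\in(X/2,X]$ is there an integer $\beta_\ell$ of $L^c$ with
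\begin{equation*}
\beta_\ell\equiv b^\ell\pmod\ell,\qquad\|\beta_\ell\|\le X^{9/10}.
\end{equation*}
\end{lemma}

\begin{proof}
Regard $L^c$ as a direct factor of $L\otimes\BQ^c$, and multiply $b$ and the $\beta_\ell$ by the discriminant of $L$. They then lie in $\cO_L\otimes\BZ[\mu_n]$ for some $n$, and have norm $O(X^{9/10})$ for the tensor product norm. By Fermat's little theorem, the congruences hold in this ring. The trace from $L$ to $L\cap\BQ^c$, applied to the first factor, annihilates $b$.

Replace $\beta_\ell$ by $(1\otimes\gamma_\ell^{-1})\beta_\ell$. The congruence becomes $\beta_\ell\equiv\Phi_\ell(b)\pmod\ell$. Here $\Phi_\ell$ is the $\ell$-th power map on the factor $\cO_L$ and on the $\ell$-primary factor of $\BZ[\mu_n]$, and the identity on the other factors.

We remove the primary factors $\BZ[\mu]$ one prime $p$ at a time. For distinct $\xi,\xi'$ in one coset of $\mu_p$, the formula $\lambda_{\xi,\xi'}(\sum\eta\,T(\eta))=T(\xi)-T(\xi')$ defines an additive map $\BZ[\mu]\to\BZ$. There are two kinds of steps.

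\emph{First kind: $b=\xi b'$, where $\xi\in\mu$ and $b'$ does not involve $\mu$.} Replace $b$ by $b'$. Replace each $\beta_\ell$ by $\lambda_{\xi,\xi'}(\beta_\ell)$, where $\xi'\ne\xi$ minimizes the centered coefficient of $\beta_\ell$ in the coset of $\xi$. For $\ell=p$, use $\xi^p$ in place of $\xi$. All congruences persist. By \eqref{eq.centered} and the Cauchy--Schwarz inequality, no norm increases.

\emph{Second kind: $b$ is not of this form.} Discard the prime $\ell=p$, and regard $\boldsymbol\beta=(\beta_\ell)_\ell$ as a single vector. By \eqref{eq.centered}, each coset $I$ contains an element $\xi_I$ at which the centered coefficients of $b$ and $\boldsymbol\beta$ have norms at most $\sqrt{2/p}\,\|b\|$ and $\sqrt{2/p}\,\|\boldsymbol\beta\|$. In the expansion
\begin{equation*}
b=\sum_I\sum_{\xi\in I\setminus\{\xi_I\}}\xi\,\lambda_{\xi,\xi_I}(b)
\end{equation*}
at least two terms are nonzero. So for one of the maps $\lambda=\lambda_{\xi,\xi_I}$,
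\begin{equation*}
0<\|\lambda b\|\le\big(2^{-1/2}+\sqrt{2/p}\big)\|b\|,\qquad\|\lambda\boldsymbol\beta\|\le\big(1+\sqrt{2/p}\big)\|\boldsymbol\beta\| .
\end{equation*}
Replace $b$ and $\boldsymbol\beta$ by their images. The remaining congruences persist.

The norm of a nonzero $b$ is bounded below in terms of $L$. So there are $O(\log X)$ steps of the second kind, and together they multiply $\|\boldsymbol\beta\|$ by at most $X^{o(1)}$. We end with $b,\beta_\ell\in\cO_L$ such that
\begin{equation*}
b\notin\BQ^c,\qquad\|b\|\ll X,\qquad\beta_\ell\equiv b^\ell\pmod\ell,\qquad\sum_\ell\|\beta_\ell\|^2\le X^{14/5+o(1)} .
\end{equation*}
After discarding $X^{9/10+o(1)}$ further primes, we have $\|\beta_\ell\|\le X^{19/20}$.

Let $(\omega_i)$ be an integral basis of $L$. Let $\phi\in\Gal(L/\BQ)$ be the Frobenius element of a prime $\mathfrak l$ above $\ell$. Then
\begin{equation*}
\mathrm{Tr}_{L/\BQ}(\omega_i\beta_\ell)\equiv\theta_{i,\phi}:=\sum_{\sigma\in\Gal(L/\BQ)}\sigma(\omega_i)\,\phi\sigma(b)\pmod{\mathfrak l}.
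\end{equation*}
Suppose that one of these congruences is not an equality. Then $\ell$ divides the norm of a nonzero number $j-\theta_{i,\phi}$, with $j\in\BZ$ and $j\ll X^{19/20}$. There are $O(X^{19/20})$ such norms, each of size $X^{O(1)}$. This accounts for $O(X^{19/20})$ primes $\ell>X/2$.

For every other $\ell$ we get $\sigma\beta_\ell=\phi\sigma b$ for all $\sigma$, because the matrix $(\sigma\omega_i)$ is invertible. Thus $\sigma\phi b=\phi\sigma b$ for all $\sigma$. It follows that $\phi$ is central in the Galois group of the normal closure of $\BQ(b)$. This group is not abelian, so its center has index at least $4$. By Chebotarev's theorem for $L$, such primes make up a proportion at most $\frac14+o(1)$.
\end{proof}

\begin{proposition}\label{prop.nonab}
Let $K$ be large in terms of $L$. Let $S$ be a ghost sequence over the integers of $L^c$, with traceless terms. Suppose that
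\begin{equation*}
\|S(k)\|\le K^{4/5}\quad(k\le K),\qquad\sum_{k\le K}\|S(k)\|^2/k\le K^{101/100}.
\end{equation*}
Then $S(k)=0$ for all $k\le K$.
\end{proposition}

\begin{proof}
Factor the underlying series as $\prod(1-w_jz^j)$, with $w_j$ integers of $L^c$. Then $S(k)=\sum_{j\mid k}jw_j^{k/j}$. Let $\cM$ be the set of minimal elements, under divisibility, of $\{j\le K:w_j\ne0\}$. We must show that $\cM$ is empty. For $j\in\cM$ we have $S(j)=jw_j$. Hence $w_j$ is traceless, $j\le K^{4/5}$, and
\begin{equation}\label{eq.M}
\sum_{j\in\cM}j\le K^{101/100}.
\end{equation}

Let $j\in\cM$ and $K^{9/10}/j\le X\le K/j$. Let $\ell\in(X/2,X]$ be a prime not dividing $j$. If $j$ is the only element of $\cM$ dividing $j\ell$, then $S(j\ell)/j=w_j^\ell+\ell w_{j\ell}$. Both $w_j$ and $S(j\ell)/j$ have norm at most $K^{4/5}/j\le X^{9/10}$. So Lemma \ref{lem.frob} gives:
\begin{quote}
$(*)$ For at least half of the primes $\ell\in(X/2,X]$, we have $\ell\nmid j$ and $\ell i\in\cM$ for some $i\mid j$.
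\end{quote}

Suppose that $\cM$ has a smallest element $j_0$. Apply $(*)$ to $j_0$ with $X=K/j_0$. We get $\gg X/\log K$ distinct elements $j_\ell=\ell i\in\cM$. By \eqref{eq.M}, at least half of them satisfy $j_\ell\le j_0K^{1/40}$.

Apply $(*)$ to each of these with $X'=K^{19/20}/j_0$. We get elements $\ell'i'\in\cM$ with $i'\mid j_\ell$. Necessarily $\ell\mid i'$, since otherwise $\ell'i'\le X'j_\ell/\ell<j_0$.

Thus there are $\gg XX'/\log^2K$ pairs $(\ell,\ell')$ whose product divides an element of $\cM$. Since $X'\ge K^{3/20}$, each element accounts for $O(1)$ pairs. The sum in \eqref{eq.M} is therefore $\gg j_0XX'/\log^2K\ge K^{23/20}/\log^2K$, a contradiction.
\end{proof}

\section{Proof of the main theorem}

We keep the sequence of cosets and the notation of Section \ref{sec.roots}. Let $L_0$ be the smallest field of definition of $Y$. We first work over $L_0^c$, and then enlarge the field.

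\begin{theorem}\label{thm.step1}
For large $N$, the set $W$ is a single orbit under $\Gal(\Qbar/L_0^c)$.
\end{theorem}

\begin{proof}
The set $W$ is nonempty by Lemma \ref{lem.good}. Suppose that, along a subsequence, it has a nonempty proper stable subset $Z$. Put $\rho=|Z|/|W|$. By Lemma \ref{lem.roots}(c), both $\rho$ and $1-\rho$ are at least $N^{-o(1)}$. By Dirichlet's theorem, choose integers $P,Q$ with
\begin{equation*}
1\le Q\le N^{1/10},\qquad|Q\rho-P|\le N^{-1/10}.
\end{equation*}

Let $\mathbf Z$ and $\mathbf W$ be the unions of the conjugates of $Z$ and $W$ over $\BQ^c$. There are $[L_0^c:\BQ^c]$ such conjugates, and they lie on distinct conjugates of $Y$. They are disjoint, because $A_y\ne0$ on $W$. Both $S_{\mathbf Z}$ and $S_{\mathbf W}$ are ghost sequences over $\cO$. Put $\nu=Q1_{\mathbf Z}-P1_{\mathbf W}$. Then
\begin{equation}\label{eq.nu}
QN^{-o(1)}\le|\nu(t)|\le Q\quad(t\in\mathbf W),\qquad\Big|\sum_{t\in W}\nu(t)\Big|\ll N^{9/10}.
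\end{equation}

Fix a small $\epsilon>0$. Let $K=\lfloor\epsilon N\log N\rfloor$ and $D=\deg f\ll N$. Put $r=0$ in case (I), and $r=\lceil3dK/N\rceil$ in case (II). We estimate in two ways the quantity
\begin{equation*}
\Omega=\sum_{K\le k<K+D}\|\Sigma(k)\|^2,\qquad\Sigma(k)=\nu\big(t^k(1-x^s)^r\big).
\end{equation*}

\noindent\textbf{Upper bound.}
By Lemma \ref{lem.energy}, Corollary \ref{cor.model} applies to $S_{\mathbf Z}$ and to $S_{\mathbf W}$, with the ranges $K_0\le3K$. By Chebyshev's estimate, $\Delta\le N^{O(\epsilon)}$. Put $\tilde S=Q\tilde S_{\mathbf Z}-P\tilde S_{\mathbf W}$, so that
\begin{equation}\label{eq.tilde}
\sum_{k\le3K}\|\tilde S(k)\|^2\le Q^2N^{2+o(1)} .
\end{equation}
Let $\tilde\nu$ be the $\BQ^c$-linear functional defined by $\tilde\nu(t^k)=\tilde S(k)$.

Let $K\le k<K+D$. Let $G$ be $G_{k,r}$ or, in case (II), $G_{k,r-1}$. Since $rsa=o(K)$, all exponents of $t$ in $G$ lie in $[K,3K]$. Each power $t^i$ occurs with a coefficient in $\frac1i\cO$. Hence
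\begin{equation*}
\nu(G)-\tilde\nu(G)\in\Delta^{-1}\cO .
\end{equation*}
The number $\nu(G)$ is a sum of boundedly many conjugates of $\nu|_W(G)$. Proposition \ref{prop.small}(b), or (c) with $\Theta=4d$, together with \eqref{eq.nu}, gives
\begin{equation*}
\|\nu(G)\|\ll N^{-1/10+O(\epsilon)} .
\end{equation*}
For $\epsilon$ small enough, this is less than $1/(2\Delta)$. A nonzero element of $\Delta^{-1}\cO$ has norm at least $1/\Delta$. Whether or not $\nu(G)=\tilde\nu(G)$, it follows that
\begin{equation*}
\|\nu(G)\|\le\|\tilde\nu(G)\| .
\end{equation*}
The binomial coefficients in \eqref{eq.G} sum to at most $2^r$. So \eqref{eq.parts}, \eqref{eq.tilde} and the triangle inequality yield
\begin{equation}\label{eq.upper}
\Omega\le4^rQ^2N^{2+o(1)} .
\end{equation}

\noindent\textbf{Lower bound.}
Let $Y^*$ and $P_*$ be as in Lemma \ref{lem.good}. Choose $y_1>1$ and a small neighborhood $U$ of $P_*$ on which $|y|\ge y_1$ in case (I), and
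\begin{equation*}
|y|\min\{1,|1-x^s|/2\}^{4d}\ge y_1
\end{equation*}
in case (II). Every root in $U$ then satisfies $|t|^K|1-x^s|^r\ge2^ry_1^{K/N}$.

A proportion $1/[L_0:\BQ]$ of the embeddings carry $Y$ to $Y^*$. Fix one of them, apply it to all the data, and keep the notation. Write
\begin{equation*}
\frac{f(t)-f(z)}{t-z}=\sum_{i=0}^{D-1}t^if_i(z),\qquad V(z)=\sum_{i=0}^{D-1}\Sigma(K+i)f_i(z).
\end{equation*}
Since $|f|_1$ is bounded, $|V|_2^2\ll\sum_i|\Sigma(K+i)|^2$. Since $f$ vanishes on $\mathbf W$, every $t\in\mathbf W$ satisfies
\begin{equation*}
V(t)=\nu(t)\,t^K(1-x^s)^rf'(t).
\end{equation*}
Apply Lemma \ref{lem.sieve} to the $\gg N$ points of $W$ in $U$. Using Lemma \ref{lem.good} and \eqref{eq.nu}, we obtain
\begin{equation*}
N\cdot Q^2N^{-o(1)}\cdot4^ry_1^{2K/N}\cdot N^2\ll N(\log N)\sum_{i=0}^{D-1}|\Sigma(K+i)|^2 .
\end{equation*}
Averaging over the embeddings gives $\Omega\ge4^rQ^2N^{2+2\epsilon\log y_1-o(1)}$. This contradicts \eqref{eq.upper}.
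\end{proof}

\begin{theorem}\label{thm.step2}
Let $L\supset L_0$ be a number field. For large $N$, the set $W$ is a single orbit under $\Gal(\Qbar/L^c)$.
\end{theorem}

\begin{proof}
We may assume that $L/\BQ$ is Galois. Suppose that $Z,Z'\subset W$ are distinct orbits. By Theorem \ref{thm.step1}, $Z'=\sigma Z$ for some $\sigma$ fixing $\BQ^c$. Put $\nu=1_Z-1_{Z'}$ and $S(k)=\nu(t^k)$. Then $\nu(1)=0$, and $S=S_Z-\sigma S_Z$ is a ghost sequence over the integers of $L^c$ with traceless terms.

By Lemma \ref{lem.energy} and Proposition \ref{prop.small}(a), we may apply Proposition \ref{prop.nonab} with $K=N/\log N$. So the first index $k_1$ with $S(k_1)\ne0$ exceeds $N/\log N$. By Vandermonde's determinant, $k_1$ exists and $k_1\le|W|\ll N$. As the earlier terms vanish, $S(k_1)/k_1$ is a nonzero algebraic integer. Therefore
\begin{equation}\label{eq.first}
\|S(k_1)\|\ge k_1>N/\log N .
\end{equation}

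In case (I), this contradicts Proposition \ref{prop.small}(b). In case (II), it contradicts Proposition \ref{prop.small}(a) unless $k_1\gg N$. In that event, fix a constant integer $r\ge dk_1/N$ and put $k=k_1-rsa$. Then $k\asymp N$. In the sum \eqref{eq.G} for $\nu(G_{k,r})$, only the term $i=r$ is nonzero. So $\|\nu(G_{k,r})\|\ge1$ by \eqref{eq.first}. But Proposition \ref{prop.small}(c) gives $\|\nu(G_{k,r})\|\ll N^{-1/4}\log N$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.curve}]
First fix a direction. After a monomial change of coordinates, the cosets in this direction are $\{x=\zeta\}$. Let $H(x,y)=0$ be the equation of $Y$. Since $x$ is not a proper power in $\Qbar(Y)$, every $H(x^j,y)$ is irreducible over $\Qbar$. By Theorem \ref{thm.tools}(3) and (1), for all but finitely many $\zeta$ the polynomial $H(\zeta,y)$ is irreducible over $L^c$ and its roots give no torsion points. So the theorem fails for only finitely many cosets in each direction.

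If it failed for infinitely many cosets in all, it would therefore fail for a sequence with pairwise distinct directions. We may normalize this sequence as in Section \ref{sec.roots}. For large $N$, Lemma \ref{lem.roots}(c) gives transversality and Theorem \ref{thm.step2} gives a single orbit. This is a contradiction.
\end{proof}

\end{document}
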